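\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}

\newtheorem{hypo}{Hypothesis}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defNH}{Definition (Normal Hyperbolicity)}
\newtheorem*{defP}{Definition (Persistence)}

\begin{document}

\title[A Converse Invariant Manifold Theory]{A Converse Invariant Manifold Theory for ODEs in the Smooth Topologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Fenichel and of Hirsch, Pugh, and Shub, an $r$-normally hyperbolic compact invariant manifold persists as a locally maximal $C^r$ manifold. Ma\~n\'e proved the converse for $r=1$. We prove the converse in the $C^r$ topology for every integer $r\ge2$, for diffeomorphisms and for manifolds of dimension at least two invariant under a flow. For smooth manifolds that are attracting, repelling, or two-sided of codimension one, we prove more: persistence as a $C^k$ manifold under $C^\infty$-small perturbations already forces $k$-normal hyperbolicity, for every $k\ge1$. The dynamics on the manifold is arbitrary, and no closing lemma is used.
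\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a system of ordinary differential equations
\begin{equation}\label{ode}
\dot x=F(x)
\end{equation}
on a smooth manifold $M$, near a compact, connected, invariant submanifold $\Gamma$ without boundary. The basic result about such manifolds is due to Fenichel \cite{Fe} and to Hirsch, Pugh, and Shub \cite{HPS}; see also \cite{BB}. It says that \emph{if $F$ and $\Gamma$ are $C^r$ and $\Gamma$ is $r$-normally hyperbolic, then for every vector field that is $C^r$-close to $F$, the orbits that remain near $\Gamma$ for all time form a $C^r$ manifold that is $C^r$-close to $\Gamma$.}

Much later work looks for hypotheses that are weaker or easier to check. Yang \cite{Ya} gives pointwise inequalities for $DF$ in which the normal expansion must exceed $r$ times the tangential expansion. In an example, he also traces numerically how the ratio of these rates limits the smoothness of a torus. Novaes and Pereira \cite{NP} treat tori whose hyperbolicity degenerates with a parameter. Without rate conditions one can still continue $\Gamma$ as an invariant set \cite{CK}, but that set need not be a manifold. Behind all these results lies the question of whether the rate conditions are necessary.

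Ma\~n\'e \cite{Ma} answered it for diffeomorphisms in the $C^1$ topology: a manifold that persists as a locally maximal $C^1$ manifold under all $C^1$-small perturbations is normally hyperbolic. Necessary conditions for vector fields are treated by Osipenko \cite{Os} and by Bronstein and Kopanskii \cite{BK}. To our knowledge these also rest on perturbations that are small only in $C^1$, although we have not been able to consult the two texts. The sharpness of the $C^1$ threshold in a model family is studied in \cite{HLW}. Berger and Bounemoura \cite[Question 1]{BB} ask under which assumptions a closed invariant $C^r$ submanifold persists under $C^r$-small perturbations. We answer this question for persistence in Ma\~n\'e's sense, that is, with local maximality.

\subsection{Main Results}

Let $F$ and $\Gamma$ be $C^r$, where $2\le r\le\infty$. Only a neighborhood of $\Gamma$ matters, so we take $M$ closed. Write $\Phi^t$ for the flow of \eqref{ode} and $\phi^t$ for its restriction to $\Gamma$. On the normal bundle $E:=TM|_\Gamma/T\Gamma$, the derivative of $\Phi^t$ induces the \emph{normal flow} $A^t_z:E_z\to E_{\phi^tz}$.

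\begin{defNH}
Let $k\ge0$ be an integer. $\Gamma$ is \emph{$k$-normally hyperbolic} if there are a continuous invariant splitting $E=E^s\oplus E^u$ and constants $C,c>0$ such that
\[
\|A^t|_{E^s_z}\|\,\|(D\phi^t_z)^{-1}\|^j\le Ce^{-ct},\qquad
\|A^{-t}|_{E^u_z}\|\,\|(D\phi^{-t}_z)^{-1}\|^j\le Ce^{-ct}
\]
for all $z\in\Gamma$, $t\ge0$, and $0\le j\le k$.
\end{defNH}

For $k\ge1$ the two bundles lift to invariant subbundles of $TM|_\Gamma$, and this is the relative normal hyperbolicity of \cite{Fe,HPS}. For $k=0$ it says only that the normal flow is hyperbolic.

We use tubular coordinates $(a,z)$, with $z\in\Gamma$ and $a\in E_z$, in which $\Gamma=\{a=0\}$. To obtain them, write $\Gamma$ as a graph in a smooth tubular neighborhood of a nearby smooth submanifold, and translate each fiber. This gives $\Gamma$ and $E$ smooth structures, and the coordinates are $C^r$. We fix smooth metrics and connections and put $\|h\|_{C^k}:=\max_{j\le k}\sup\|\nabla^jh\|$ for sections $h$ of $E$.

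\begin{hypo}\label{H1}
There are a compact neighborhood $U$ of $\Gamma$ and an open $C^r$ neighborhood $\cU$ of $F$ such that, for every $G\in\cU$, the largest $G$-invariant subset of $U$ is the graph of a $C^k$ section $h_G$ of $E$. Moreover, $h_F=0$.
\end{hypo}

\begin{defP}
$\Gamma$ is \emph{$(r,k)$-persistent} if Hypothesis \ref{H1} holds and $\|h_G\|_{C^k}\to0$ as $G\to F$ in the $C^r$ topology.
\end{defP}

Ma\~n\'e's theorem concerns $(1,1)$-persistence. Our first theorem is the converse of the classical theorem in every higher finite smoothness.

\begin{thm}\label{thm1}
Let $r\ge2$ be an integer, let $F$ and $\Gamma$ be $C^r$, and let $\dim\Gamma\ge2$. Then $\Gamma$ is $(r,r)$-persistent if and only if it is $r$-normally hyperbolic. For the ``only if'' part, it suffices that Hypothesis \ref{H1} holds with $k=r$ and that $\sup_{G\in\cU}\|h_G\|_{C^r}<\infty$.
\end{thm}

Our second theorem admits only perturbations that are small together with all their derivatives, while the manifold is required to have only $k$ derivatives.

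\begin{hypo}\label{H2}
At least one of the following holds:
\begin{enumerate}
\item[(a)] the normal flow is hyperbolic;
\item[(b)] $\Gamma$ is asymptotically stable for $F$ or for $-F$;
\item[(c)] $\Gamma$ is a two-sided hypersurface.
\end{enumerate}
\end{hypo}

\begin{thm}\label{thm2}
Let $F$ and $\Gamma$ be $C^\infty$, suppose that Hypothesis \ref{H2} holds, and let $k\ge1$ be an integer. Then $\Gamma$ is $(\infty,k)$-persistent if and only if it is $k$-normally hyperbolic.
\end{thm}

No rate of attraction is assumed in (b), and (c) holds for every compact hypersurface of $\R^n$. In particular, a smooth attracting manifold that persists as a $C^1$ manifold under $C^\infty$-small perturbations also persists under $C^1$-small ones. Both theorems carry over to diffeomorphisms; see Corollary \ref{cor:maps}.

We do not know whether Hypothesis \ref{H2} can be removed. Thus the question remains open for a general manifold of saddle type when $r>k$. For smooth $F$ and $\Gamma$, case (a) reduces it to the hyperbolicity of the normal flow.

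\subsection{The Problem of Smooth Perturbations}

In the $C^1$ topology one can change the derivative along a finite piece of orbit by any small amount without moving the orbit \cite{Fr}. One can also remove the nonlinear terms near $\Gamma$. Neither operation is small in $C^2$. Nor can one reduce to periodic orbits, where the loss of smoothness is classical. There may be none, and hyperbolicity may fail through the merging of invariant bundles while the Lyapunov exponents stay apart \cite{HL}.

For Theorem \ref{thm1} we force the system along an orbit with a wave of length $\rho$ and amplitude $\rho^r$. The perturbed manifold may move by much more than $\rho$, and this would scramble the phase of the wave. We use Brouwer's theorem to tune the wave to the manifold that the wave itself produces. In the limit $\rho\to0$, the bound on $\|h_G\|_{C^r}$ becomes an inequality for the linearized flow (Proposition \ref{key}). Ergodic and topological arguments convert this inequality into $r$-normal hyperbolicity.

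For Theorem \ref{thm2} we fix the shape of the forcing and make its amplitude exponentially small in the time $N$ for which orbits are followed. Pesin theory then controls these orbits. If the rate condition fails, $\Gamma$ contains a strong stable disc, and we attach to each of its points a linear map $\cM$ defined on forcing terms. A Borel--Cantelli argument shows that recurrence cannot make $\cM$ degenerate. For $k\ge2$, persistence would force $\cM=0$. For $k=1$, we use the surjectivity of $\cM$ to steer an orbit into contradiction with a cone condition.

Several ingredients are borrowed. Wave packets transported along orbits are a standard tool for weighted composition operators \cite{CL}. Deducing a dichotomy from the absence of bounded solutions follows Sacker and Sell \cite{SS}. Strong stable manifolds as an obstruction to invariant submanifolds appear in \cite{Ma,BC}. The map $\cM$ is of Melnikov type and is related to the series studied in \cite{KMY}.

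\subsection{Organization}

Sections \ref{S2} and \ref{S3} prove the ``only if'' parts of Theorems \ref{thm1} and \ref{thm2}. The ``if'' parts are the classical theorem. Section \ref{S4} draws four consequences. The standard results that we quote are listed as (A1)--(A7) in Appendix \ref{app}.

\section{Proof of Theorem \ref{thm1}}\label{S2}

Two kinds of perturbation are used throughout the paper. A section $w$ of $E$ defines the vector field $(\dot a,\dot z)=(w(z),0)$, which we also call $w$. The field $(\dot a,\dot z)=(a,0)$ is called $Z$. Both are multiplied by a fixed smooth cutoff equal to $1$ near $U$. By the construction of the coordinates, $Z$ is a $C^r$ field on $M$, and the $C^r$ norm of the field $w$ is at most a constant times $\|w\|_{C^r}$.

The field $F+\delta Z$ leaves $\Gamma$ invariant, induces the flow $\phi^t$ on it, and has normal flow $e^{\delta t}A^t$. Under Hypothesis \ref{H1}, therefore,
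\begin{equation}\label{twist}
h_{F+\delta Z}=0\quad\text{for all small }\delta .
\end{equation}

\begin{lem}\label{cont}
Assume Hypothesis \ref{H1}, with $k\ge1$ and $\sup_\cU\|h_G\|_{C^k}<\infty$. If $G_j,G\in\cU$ and $G_j\to G$ uniformly, then $h_{G_j}\to h_G$ in $C^{k-1}$.
\end{lem}

\begin{proof}
The sequence is precompact in $C^{k-1}$. The graph of any limit is a $G$-invariant subset of $U$, so the limit is $h_G$.
\end{proof}

For the rest of this section we make the assumptions of Theorem \ref{thm1}, in the form given in its last sentence. Choose $\eps_0,B>0$ and a neighborhood $\cU'$ of $F$ such that
\begin{equation}\label{eB}
G+w\in\cU,\quad \|h_{G+w}-h_G\|_{C^r}\le B
\qquad\text{for }G\in\cU',\ \|w\|_{C^r}<\eps_0 .
\end{equation}

\subsection{An Inequality along Orbits}

Let
\[
\cC:=\{(z,\xi): z\in\Gamma,\ \xi\in T_z^*\Gamma\setminus\{0\},\ \xi(F(z))=0\}.
\]
Since $\dim\Gamma\ge2$, this set has points over every $z$. For $(z,\xi)\in\cC$ and $\psi\in E_z^*\setminus\{0\}$, put $z(t):=\phi^tz$ and
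\[
\xi(t):=\xi\circ(D\phi^t_z)^{-1},\qquad
\psi(t):=\psi\circ(A^t_z)^{-1},\qquad
m(t):=\frac{|\psi(t)|}{|\xi(t)|^r}.
\]

\begin{lem}\label{dense}
Let $(z,\xi)\in\cC$, where $z$ is a regular point or a nondegenerate zero of $F|_\Gamma$. If $\Gamma'\subset\Gamma$ is dense near $z$, then $(z,\xi)$ is a limit of points of $\cC$ lying over $\Gamma'$.
\end{lem}

\begin{proof}
This is clear at a regular point. At a nondegenerate zero, work in a chart and take $e\in\ker\xi\setminus\{0\}$. The field takes the value $se$ at a point that tends to $z$ as $s\to0$. Apply the regular case at these points.
\end{proof}

\begin{prop}\label{key}
Let $K:=(\pi/2)^rB/\eps_0$. For all $z,\xi,\psi$ as above and all $t_0<t_1$,
\begin{equation}\label{keyineq}
\int_{t_0}^{t_1}m(t)\,dt\le K\big(m(t_0)+m(t_1)\big).
\end{equation}
\end{prop}

\begin{proof}
We may take $t_0=0$ and $t_1=T$. In Steps 1--3 we assume that $z$ is neither an equilibrium nor periodic.

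\emph{Step 1: the forcing.}
Take $C^r$ flow-box coordinates $(\tau,u)$ on a neighborhood in $\Gamma$ of the arc $z([0,T])$, so that the flow is translation in $\tau$ and $z(t)=(t,0)$. Since $\xi(F(z))=0$, we can arrange that $\xi(t)=du_1$ along the arc. For small $a\in E_z$, the $F$-orbit of $(a,z)$ projects to a curve $u=c_a(\tau)$. Here $c_a$ depends continuously on $a$ in the $C^r$ norm, and $c_0=0$. Put $\theta_a:=u-c_a(\tau)$, with first component $\theta_{a,1}$.

Let $W$ be a smooth section of $E$, supported in the part $0<\tau<T$ of the box, such that
\begin{equation}\label{Wbound}
|W(z(t))|\,|\xi(t)|^r<\eps_0\qquad(0\le t\le T).
\end{equation}
Let $\chi$ be a bump function with values in $[0,1]$ that equals $1$ near $0$. Define
\[
w_{a,\rho}:=\rho^r\cos(\theta_{a,1}/\rho)\,\chi(\theta_a/\sqrt\rho)\,W .
\]
Expand the derivatives of order at most $r$ by the product and chain rules. As $\rho\to0$, every term tends to zero except the one in which the cosine is differentiated $r$ times. That term has norm at most $|W|\,|d\theta_{a,1}|^r$. By \eqref{Wbound}, $\|w_{a,\rho}\|_{C^r}<\eps_0$ for all $a$ in a fixed small closed ball and all small $\rho$.

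By Lemma \ref{cont}, the map $a\mapsto h_{F+w_{a,\rho}}(z)$ is continuous on this ball and tends to zero uniformly as $\rho\to0$. By Brouwer's theorem it has a fixed point $a=a_\rho$, and $a_\rho\to0$. Write $w:=w_{a_\rho,\rho}$ and $h:=h_{F+w}$. Then
\begin{equation}\label{hprops}
h(z)=a_\rho,\qquad \|h\|_{C^r}\le B,\qquad \|h\|_{C^{r-1}}\to0\quad(\rho\to0).
\end{equation}

\emph{Step 2: the invariance equation.}
Use smooth charts of $\Gamma$ centered at $z$ and at $z(T)$, together with trivializations of $E$, all isometric at the centers. For $y$ near $0$, define $\alpha$ and $\beta$ by
\[
\Phi^T(h(y),y)=(\alpha(y),\beta(y)).
\]
Let $v$ range over a bounded subset of $T_z\Gamma$, and let $x(t)$ be the orbit of $F+w$ that starts at $(h(\rho v),\rho v)$. By \eqref{hprops}, $x(0)=(a_\rho,0)+\rho(0,v)+o(\rho)$. Moreover, $x(t)$ stays within $O(\rho^r)=o(\rho)$ of $\Phi^t(x(0))$ for $0\le t\le T$. Since $\theta_{a_\rho}$ vanishes along the $F$-orbit of $(a_\rho,z)$, its value at $x(t)$ is $\rho\,du(v)+o(\rho)$. Hence
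\[
w(x(t))=\rho^r\cos(\xi(v))\,W(z(t))+o(\rho^r).
\]
Integrating $\frac{d}{dt}\Phi^{T-t}(x(t))=D\Phi^{T-t}\,w(x(t))$, we find that $x(T)$ has base coordinate $\beta(\rho v)+O(\rho^r)$ and fiber coordinate
\[
\alpha(\rho v)+\rho^r\cos(\xi(v))\int_0^TA^{T-t}W(z(t))\,dt+o(\rho^r).
\]
The point $x(T)$ lies on the graph of $h$, and $Dh\to0$. Applying $\psi(T)$ gives
\begin{equation}\label{inveq}
H_1(\rho v)-H_0(\rho v)=\rho^r I\cos(\xi(v))+o(\rho^r),
\end{equation}
where
\[
H_0:=\psi(T)\circ\alpha,\qquad H_1:=\psi(T)\circ h\circ\beta,\qquad
I:=\int_0^T\psi(t)\big(W(z(t))\big)\,dt .
\]

\emph{Step 3: finite differences.}
The map $\Phi^T$ is $C^r$ and preserves $\{a=0\}$. By the chain rule and \eqref{hprops}, we have, for $y=O(\rho)$ and each fixed vector $e$,
\begin{align*}
|D^rH_0(y)(e,\dots,e)|&\le B\,|\psi(0)|\,|e|^r+o(1),\\
|D^rH_1(y)(e,\dots,e)|&\le B\,|\psi(T)|\,|D\phi^Te|^r+o(1).
\end{align*}
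Choose $e_0,e_1\in T_z\Gamma$ such that
\[
\xi(e_0)=\xi(e_1)=\pi,\qquad |e_0|=\pi/|\xi(0)|,\qquad |D\phi^Te_1|=\pi/|\xi(T)|.
\]
Let $\Delta_e\varphi(v):=\varphi(v+e)-\varphi(v)$, and apply $\Delta_{e_0}^r\Delta_{e_1}^r$ to \eqref{inveq} at $v=0$. Each difference multiplies the cosine by $-2$. On the left we estimate $H_0$ by means of $\Delta_{e_0}^r$ and $H_1$ by means of $\Delta_{e_1}^r$. The other $r$ differences cost a factor $2^r$. Dividing by $\rho^r$ and letting $\rho\to0$, we obtain
\[
4^r|I|\le2^r\pi^rB\,\big(m(0)+m(T)\big).
\]
The supremum of $I$ over all $W$ satisfying \eqref{Wbound} is $\eps_0\int_0^Tm\,dt$. This proves \eqref{keyineq}.

\emph{Step 4: the remaining points.}
By \eqref{eB}, Steps 1--3 apply with the same $K$ to every $G\in\cU'$ and the graph of $h_G$, once the fibers are translated by $h_G$. Suppose that all equilibria and periodic orbits of $G$ are hyperbolic. Then there are countably many of them, so their complement in the graph is dense. By Lemma \ref{dense} and continuity, \eqref{keyineq} holds on the whole set $\cC_G$ that corresponds to $G$.

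Every $(z,\xi)\in\cC$ is a limit of points of $\cC_G$ for such fields $G\to F$. If $F(z)\ne0$, this follows from (A7). If $F(z)=0$, first perturb $F$ so that $z$ becomes a nondegenerate zero in $M$, and then apply (A7). The resulting field has a zero near $z$. This zero lies on the graph by Hypothesis \ref{H1}, and every nonzero covector there belongs to $\cC_G$. Finally, $h_G\to0$ in $C^1$ by Lemma \ref{cont}, so the functions $m$ converge uniformly on $[0,T]$.
\end{proof}

\subsection{The Absence of Bounded Adjoint Orbits}

\begin{lem}\label{double}
There is $T>0$, independent of $z,\xi,\psi$, such that $m_j:=m(jT)$ satisfies $\max\{m_{j-1},m_{j+1}\}\ge2m_j$ for all $j\in\Z$.
\end{lem}

\begin{proof}
It suffices to treat $j=0$. Let $J(t):=\int_{-t}^tm$. By \eqref{keyineq}, $J\le KJ'$. By compactness, $J(1)\ge c\,m(0)$ with a uniform $c>0$. So for $t\ge1$,
\[
K\big(m(-t)+m(t)\big)\ge J(t)\ge c\,e^{(t-1)/K}m(0).\qedhere
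\]
\end{proof}

It follows that if $m_j\ge m_{j-1}$, then $m_{i+1}\ge2m_i$ for all $i\ge j$. The same holds with time reversed. In particular, \emph{$m$ grows exponentially in at least one direction of time.}

By a \emph{sink} we mean an equilibrium or periodic orbit that is hyperbolic and attracting for the flow $\phi^t$ on $\Gamma$. A \emph{source} is a sink of the reversed flow. The following fact is well known; compare \cite{Ka}.

\begin{lem}\label{sink}
If all exponents of an ergodic measure $\mu$ on $T\Gamma/\R F$ are negative, then $\mu$ is supported on a sink.
\end{lem}

\begin{proof}
This is clear if $\mu$ sits on an equilibrium. Otherwise a typical point $x$ is recurrent, and by (A2) it has a stable disc in $\Gamma$ of codimension one, transverse to $F$. Take a large $t$ for which $\phi^tx$ is close to $x$. Then $\phi^t$, followed by projection along the flow, is a contraction of the disc. Its fixed point lies on a sink that attracts $x$. Being recurrent, $x$ lies on this sink.
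\end{proof}

\begin{lem}\label{mono}
Let $(z,\xi)\in\cC$ and $\psi\in E_z^*\setminus\{0\}$.
\begin{enumerate}
\item If $z$ is not on a source and $\psi(t)$ is bounded for $t\ge0$, then $m_1\le m_0/2$.
\item If $z$ is not on a sink and $\psi(t)$ is bounded for $t\le0$, then $m_1\ge2m_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The second statement is the first for $-F$. If the first fails, Lemma \ref{double} gives $m_2\ge2m_1$, and hence $m_{i+1}\ge2m_i$ for all $i\ge1$.

Consider the orbit $(z(t),[\psi(t)],[\xi(t)])$ in the compact projectivized bundle, and take a limit of its forward time averages. On the support of this invariant measure, $m(t)\ge c\,2^{t/T}m(0)$ for $t\ge0$. The integral of $\log(|\psi(1)|/|\psi(0)|)$ is at most $0$, because $\psi(t)$ is bounded along the original orbit. Choose an ergodic component with the same two properties. At its typical points $(z',[\psi'],[\xi'])$, the covectors $\psi'$ and $\xi'$ have two-sided exponents $p$ and $q$ with $p\le0$ and $p-rq>0$. Thus $q<0$.

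Let $\mu$ be the projection of this component to $\Gamma$. It is supported in the $\omega$-limit set of $z$, which meets no source because $z$ is not on one. Apply Lemma \ref{sink} to $-F$ and pass to the dual bundle. We find that at typical $z'$ there is $(z',\xi'')\in\cC$ with two-sided exponent $q''\ge0$.

Now form $m$ from $\psi'$ and $\xi'+\xi''$. As $t\to+\infty$ it has exponent $p-rq''\le0$. As $t\to-\infty$ the term $\xi'$ dominates, so $m(t)=e^{(p-rq)t+o(|t|)}\to0$. Thus $m$ grows exponentially in neither direction, which is impossible.
\end{proof}

\begin{prop}\label{noadj}
For no $z\in\Gamma$ and $\psi\in E^*_z\setminus\{0\}$ is $\psi(t)$ bounded on $\R$.
\end{prop}

\begin{proof}
Suppose that $\psi(t)$ is bounded. By Lemma \ref{mono}, $z$ lies on a sink or source $O$. This orbit then has a normal exponent equal to zero. Choose a compact neighborhood $U'\subset U$ of $O$ in $M$ such that $O$ is the largest invariant subset of $U'\cap\Gamma$. By \eqref{twist}, $O$ is the largest invariant subset of $U'$ for $F+\delta Z$, for all small $\delta$. For small $\delta\ne0$ it is hyperbolic in $M$, and it has more unstable directions for $\delta>0$ than for $\delta<0$. This contradicts (A5).
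\end{proof}

\subsection{The Hyperbolicity of the Normal Flow}

Embed $E$ isometrically in a trivial bundle $\Gamma\times\R^D$, with orthogonal projections $\Pi_z:\R^D\to E_z$. A \emph{$\delta$-chain} is a sequence of points $z_j\in\Gamma$ and linear maps $A_j:E_{z_j}\to E_{z_{j+1}}$, $j\in\Z$, such that $(z_{j+1},A_j)$ is within $\delta$ of $(\phi^1z_j,A^1_{z_j})$.

\begin{lem}\label{onto}
There are $\delta,K_0>0$ such that, along every $\delta$-chain and for every bounded sequence $b_j\in E_{z_{j+1}}$, the equation $a_{j+1}=A_ja_j+b_j$ has a solution with $\|a\|_\infty\le K_0\|b\|_\infty$.
\end{lem}

\begin{proof}
For finitely supported sequences $\psi_j\in E^*_{z_j}$, let $(L\psi)_j:=\psi_j-\psi_{j+1}A_j$. There are $\delta,C>0$ such that $\|\psi\|_\infty\le C\|L\psi\|_\infty$ along all $\delta$-chains. Otherwise we could normalize, shift the maximum to $j=0$, and pass to a limit that contradicts Proposition \ref{noadj}.

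Apply this estimate to $e^{-c|j-n|}\psi_j$, with $c>0$ small. It gives
\[
|\psi_n|\le2C\sum_je^{-c|j-n|}|(L\psi)_j|.
\]
Summing over $n$, we get $\|\psi\|_1\le K_0\|L\psi\|_1$. By the Hahn--Banach theorem, the functional $L\psi\mapsto\sum_j\psi_{j+1}(b_j)$ is represented by a sequence $a$ with $\|a\|_\infty\le K_0\|b\|_\infty$. This sequence is a solution.
\end{proof}

\begin{lem}\label{nobdd}
The normal flow has no nonzero orbit that is bounded on $\R$.
\end{lem}

\begin{proof}
Otherwise there is $e_0\in E_{z_0}$ with $|e_0|=1$ and $|A^je_0|\le2$ for all $j\in\Z$. Fix $n>6K_0$. If $\delta$ is small enough, then along every $\delta$-chain through $z_0$ the sequence $(1-|j|/n)_+\Pi_{z_j}A^je_0$ solves the homogeneous equation up to an error of size at most $3/n$. By Lemma \ref{onto}, the chain carries an exact solution $c$ with
\begin{equation}\label{convexset}
c_{j+1}=A_jc_j,\qquad \|c\|_\infty\le3,\qquad |c_0-e_0|\le\tfrac12 .
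\end{equation}

Since $\Gamma$ is invariant, Hadamard's lemma gives
\[
\Phi^{\pm1}(a,z)=\big(A^\pm(a,z)\,a,\ \phi^\pm(a,z)\big),
\]
where $A^\pm(a,z):E_z\to E_{\phi^\pm(a,z)}$ is linear, is continuous in $(a,z)$, and equals $A_z^{\pm1}$ at $a=0$.

Fix a small $\eps>0$. Let $X$ be the set of sequences $b\in(\R^D)^\Z$ with $\|b\|_\infty\le3$. It is convex, and compact in the product topology. For $b\in X$ we construct a chain, starting from $z_0$ and writing $a_j:=\eps\Pi_{z_j}b_j$:
\begin{align*}
z_{j+1}&:=\phi^+(a_j,z_j),& A_j&:=A^+(a_j,z_j)&&(j\ge0),\\
z_{j-1}&:=\phi^-(a_j,z_j),& A_{j-1}&:=A^-(a_j,z_j)^{-1}&&(j\le0).
\end{align*}
For small $\eps$ this is a $\delta$-chain. Assign to $b$ the set of sequences $c_j\in E_{z_j}$ that satisfy \eqref{convexset}. This correspondence has nonempty convex values in $X$ and a closed graph, so by (A6) it has a fixed point $b$. Then $(\eps b_j,z_j)$ is an orbit of $\Phi^1$, and $b_0\neq0$. For small $\eps$ the corresponding orbit of $F$ lies in $U\setminus\Gamma$, contrary to $h_F=0$.
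\end{proof}

By Lemmas \ref{onto} and \ref{nobdd} and by (A4), the normal flow is hyperbolic, with a splitting $E=E^s\oplus E^u$.

\subsection{The Rate Conditions}\label{rates}

Let $\psi\in E_z^*\setminus\{0\}$ annihilate $E^u_z$. Then $\psi(t)$ is bounded for $t\le0$. By Lemma \ref{mono}, $m(T)\ge2m(0)$ whenever $z$ is not on a sink. Each sink is nowhere dense in $\Gamma$ and has a neighborhood that meets no other sink. By Lemma \ref{dense} and the continuity of $E^u$, the inequality therefore holds for all $(z,\xi)\in\cC$.

Let $\mu$ be ergodic, let $\nu<0$ be one of its normal exponents, and let $\lambda$ be one of its exponents on $T\Gamma/\R F$. Choose $\psi$ and $\xi$ in the dual Oseledets spaces with exponents $-\nu$ and $-\lambda$. Iterating $m(T)\ge2m(0)$ gives $\nu<r\lambda$. The only other tangential exponent is the exponent $0$ of $F$, which is present when $\mu$ does not sit on an equilibrium, and $\nu<0$ covers it. The positive normal exponents are treated by reversing time. By (A3), $\Gamma$ is $r$-normally hyperbolic. This proves Theorem \ref{thm1}. \qed

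\section{Proof of Theorem \ref{thm2}}\label{S3}

In this section $F$ and $\Gamma$ are smooth and $\Gamma$ is $(\infty,k)$-persistent.

\subsection{Reduction to a Hyperbolic Normal Flow}

\begin{lem}\label{cb}
In Hypothesis \ref{H2}, {\rm(c)} implies {\rm(b)}.
\end{lem}

\begin{proof}
Here $E=\Gamma\times\R$. For a small constant $s>0$, let $h^\pm$ be the section that corresponds to the forcing $w=\pm s$. Along orbits of $F$,
\begin{equation}\label{cross}
\tfrac{d}{dt}\big(a-h^\pm(z)\big)=\mp s\qquad\text{on the graph of }h^\pm .
\end{equation}
So $\{0<a<h^+\}$ is positively invariant under $F$, and $\{0<a<h^-\}$ is negatively invariant.

Suppose that, along some orbit in $\Gamma$, each of $h^+$ and $h^-$ takes a positive value. Then a nearby orbit with $a>0$ meets both sets and stays in $U$ for all time, contrary to $h_F=0$. In the same way, $h^+$ and $h^-$ cannot both take negative values along one orbit in $\Gamma$.

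By \eqref{cross}, the zeros of $h^\pm$ along orbits in $\Gamma$ are simple. If one of the two functions had a zero, it would take both signs along that orbit. The other would then vanish identically along it, which is impossible. So $h^+$ and $h^-$ have no zeros and have opposite signs. The region between their graphs is a trapping region for $F$ or for $-F$, and its largest invariant subset is $\Gamma$.
\end{proof}

\begin{lem}\label{ba}
In Hypothesis \ref{H2}, {\rm(b)} implies {\rm(a)}.
\end{lem}

\begin{proof}
Let $\Gamma$ be asymptotically stable for $F$. There are a compact neighborhood $U'$ of $\Gamma$ and $T>0$ with $\Phi^T(U')\subset\interior U'$ and $\Phi^{[0,T]}(U')\subset\interior U$. The same inclusions hold for $F+\delta Z$ with $\delta>0$ small. So the forward orbits of this field that start in $U'$ stay in $U$.

Suppose that an ergodic measure has a nonnegative normal exponent for $F$. For $F+\delta Z$ this exponent is positive. By (A2), the unstable disc of a typical point is not tangent to $\Gamma$. Points of this disc near its center have their full orbits in $U$, and some of them are not in $\Gamma$. This contradicts \eqref{twist}. Hence all normal exponents are negative, and (A3) shows that the normal flow contracts uniformly.
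\end{proof}

We now suppose that $\Gamma$ is not $k$-normally hyperbolic and derive a contradiction. Lowering $k$ if necessary, we may assume that $\Gamma$ is $(k-1)$-normally hyperbolic, with $k\ge1$.

Fix a finite atlas of $\Gamma$ with linear trivializations of $E$. Choose a continuous norm $|\cdot|_*$ in which $A^1$ strictly contracts $E^s$ and strictly expands $E^u$, and define the cone field
\[
\cK:=\{a^s+a^u:\ |a^s|_*\le|a^u|_*\}.
\]
Let $\eta>0$ be small in terms of these data, and shrink $\cU$ so that $\|h_G\|_{C^k}\le\eta$ on $\cU$. We call $H:=a-h_G(z)$ the \emph{height} of the point $(a,z)$. If $|a|\le\eta$ and $\cU$ is small enough, the image of this point under the time-one map of $G$ has height $A_z^1H+O(\eta|H|)$. Hence, for $|a|\le\eta$,
\begin{equation}\label{cone}
\text{if the height of a point is in $\cK$, so is the height of its image.}
\end{equation}

By (A3), after reversing time if necessary before the above choices, there is an ergodic measure $\mu$ with least tangential exponent $\lambda$ and a normal exponent $\nu$ such that $k\lambda\le\nu<0$. We replace $F$ by $F+\delta Z\in\cU$ for a suitable small $\delta>0$. Then $h_F=0$ still holds, $\Gamma$ is still $(k-1)$-normally hyperbolic, no normal exponent of $\mu$ equals a tangential one, and
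\begin{equation}\label{strict}
k\lambda<\nu<0 .
\end{equation}
From now on we use only the bound $\|h_G\|_{C^k}\le\eta$, and no longer the convergence of $h_G$ in $C^k$.

\subsection{The Linear Response}

For a section $u$, let $(A^t_*u)(z):=A^tu(\phi^{-t}z)$, and let $Ju(z)$ be its $(k-1)$-jet at $z$. For a smooth section $w$, put $b_w:=\int_0^1A_*^tw\,dt$.

Given smooth sections $w_1,\dots,w_d$ and a small $s\in\R^d$, we write $w_s:=\sum s_iw_i$ and $h_s:=h_{F+w_s}$. The time-one map of $F+w_s$ is denoted by $g_s$.

\begin{lem}\label{response}
For every smooth $w$, the equation $u=A^1_*u+b_w$ has a unique $C^{k-1}$ solution $u_w$. With $C,c>0$ independent of $w$,
\begin{equation}\label{green}
|Ju_w(z)|\le C\sum_{n\in\Z}e^{-c|n|}\,|Jb_w(\phi^nz)| .
\end{equation}
Moreover, $h_s=u_{w_s}+o(|s|)$ in $C^{k-1}$ as $s\to0$.
\end{lem}

\begin{proof}
The operator $A^1_*$ induces a linear cocycle $\hat A$ on $(k-1)$-jets. It is block triangular, and its diagonal blocks act on symmetric $j$-linear maps from $T\Gamma$ to $E$, for $j\le k-1$. These blocks are hyperbolic by $(k-1)$-normal hyperbolicity, so $\hat A$ is hyperbolic. Thus the jet equation has a unique bounded solution along each orbit. These solutions form a continuous section, which satisfies the bound in \eqref{green}.

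The map $g_s$ acts on small jets $Y$ of graphs, smoothly in $(Y,z,s)$, by
\[
Y'=\hat A_zY+Jb_{w_s}(\phi^1z)+O(|Y|^2+|s|^2),\qquad z'=\phi^1z+O(|Y|+|s|).
\]
The jets of $h_s$ form an invariant set, and $\|h_s\|_{C^{k-1}}\to0$ by Lemma \ref{cont}. Suppose that $\|h_s\|_{C^{k-1}}/|s|$ is unbounded as $s\to0$. Normalizing the orbit through a largest jet then gives, in the limit, a nonzero bounded orbit of $\hat A$. This is impossible, so $\|h_s\|_{C^{k-1}}=O(|s|)$.

Now let $s\to0$ with $w_s/|s|\to w$, and take orbits whose initial base points converge. Every limit of their jets divided by $|s|$ is the bounded solution of the linear jet equation for $w$. So $Jh_s/|s|$ converges uniformly to that solution. This proves both the existence of $u_w$ in $C^{k-1}$ and the expansion.
\end{proof}

\subsection{An Obstruction on the Strong Stable Disc}

Choose $0<\gamma<|\lambda|/2$ such that $\mu$ has no exponent, normal or tangential, in
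\[
(0,\gamma]\cup(\lambda,\lambda+\gamma]\cup(k\lambda,k\lambda+\gamma].
\]
Put $\beta:=k\lambda+\gamma$ and $\eps:=\gamma/(100k)$. By \eqref{strict}, $\beta<\nu<0$.

Fix a $\mu$-typical point $x$, and let $x_n:=\phi^nx$. Near $x_n$ we use a chart of the atlas, translated so that $x_n$ is the origin, and we identify points with their coordinates. Let
\[
L_n:=D\Phi^1(x_n),\qquad B_n:=D\phi^1(x_n),\qquad A_n:=A^1_{x_n}.
\]
For finite or infinite sequences indexed by $n\ge0$, put $\|\zeta\|_\omega:=\sup_ne^{-\omega n}|\zeta_n|$.

\begin{lem}\label{LP}
Let $M_n$ be one of $L_n$, $B_n$, $A_n$. Let $\omega$ not be one of its exponents, and let $P_n^<$ and $P_n^>$ be the Oseledets projections for the exponents below and above $\omega$. The equation
\[
\zeta_{n+1}=M_n\zeta_n+R_n\qquad(0\le n<N)
\]
has a unique solution with prescribed $P_0^<\zeta_0$ and $P_N^>\zeta_N$. With $C$ independent of $N$,
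\begin{equation}\label{LPest}
\|\zeta\|_\omega\le C\big(|P_0^<\zeta_0|+e^{(\eps-\omega)N}|P_N^>\zeta_N|+\|R\|_{\omega-\eps}\big).
\end{equation}
This also holds for $N=\infty$, with the terminal condition replaced by $\|\zeta\|_\omega<\infty$ and the middle term omitted. All of this remains true if $M_n$ is changed by at most $c\,e^{-\eps n}$, with $c$ small.
\end{lem}

\begin{proof}
Write $M_{n,i}$ for the transition from time $i$ to time $n$. By (A1) there is $c'>0$ such that $\|M_{n,i}P_i^<\|$ for $n\ge i$, and $\|M_{n,i}P_i^>\|$ for $n\le i$, are at most $Ce^{\omega(n-i)-c'|n-i|+\eps i}$. Solve for the first component forward and for the second backward, and sum the geometric series. The last statement follows by a Neumann series.
\end{proof}

Let $\pi_n$ be the Oseledets projection of $T_{x_n}M$ onto the space with exponent $\lambda$. This space lies in $T_{x_n}\Gamma$. Let $W\subset\Gamma$ be the strong stable disc at $x$ that is tangent to it. For $y\in W$ write $y_n:=\phi^ny$. By (A2), $\pi_n$ maps $\phi^n(W)$ homeomorphically onto a neighborhood of $0$ in its range, and
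\begin{equation}\label{ss}
|y_n|,\ |\pi_ny_n|\ \in\ \big[\,C^{-1}e^{(\lambda-\eps)n}|y|,\ Ce^{(\lambda+\eps)n}|y|\,\big]\qquad(n\ge0).
\end{equation}
Consider the sphere $S:=\{y\in W:|\pi_0y|=\kappa\}$. The radius $\kappa$ is taken small in terms of the data fixed so far. In particular, it does not depend on any forcing term. By \eqref{ss}, Lemma \ref{LP} applies with $A^1_{y_n}$ in place of $A_n$, for every $y\in S$.

\begin{lem}\label{BCl}
No $y\in S$ is an equilibrium, is periodic, or lies on the orbit of $x$. For almost every small $\kappa$ we have $\dist(\phi^tx,S)\ge t^{-2}$ for all large $|t|$.
\end{lem}

\begin{proof}
The point $x$ is recurrent, and $\dist(\phi^tx,\phi^ty)\to0$ as $t\to+\infty$. So each of the three alternatives implies that $y=\phi^\tau x$ for some $\tau$. Choose $t_j\to+\infty$ with $\phi^{t_j}x\to x$. Then $\phi^{t_j}y$ converges both to $y$ and to $x$, which is impossible.

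The second claim is trivial if $F(x)=0$. Otherwise $F(x)$ has exponent $0$ and is not tangent to $W$. So the function $|\pi_0y|$ on $W$ extends to a Lipschitz function on a flow box around $x$ that is constant on the orbit segments of the box. The arc $\phi^{[n,n+1]}x$ meets a bounded number of these segments. Hence the set of $\kappa$ for which this arc comes within $2n^{-2}$ of $S$ has measure $O(n^{-2})$. Apply the Borel--Cantelli lemma.
\end{proof}

Fix such a $\kappa$, and let $y\in S$. For a smooth section $w$, let $T_n$ be the Taylor polynomial of degree $k-1$ of $u_w$ at $x_n$. Put
\[
\bar d_n:=u_w(y_n)-T_n(y_n),\qquad e_n:=\bar d_{n+1}-A^1_{y_n}\bar d_n .
\]
By the equation for $u_w$, the polynomial $T_{n+1}$ is the Taylor polynomial of $A_*^1T_n+b_w$, and
\begin{equation}\label{en}
e_n=(A^1_*T_n+b_w-T_{n+1})(y_{n+1}).
\end{equation}
Hence $|e_n|\le C\|w\|_{C^k}e^{k(\lambda+\eps)n}$, and in particular $\|e\|_{\beta-\eps}\le C\|w\|_{C^k}$.

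Let $Q^<$ and $Q$ be the Oseledets projections of $E_x$ for the exponents in $(-\infty,\beta)$ and in $(\beta,0)$. Then $Q\ne0$, and $Q^<+Q$ is the projection onto $E^s_x$ along $E^u_x$. By Lemma \ref{LP} there is a unique sequence $\alpha$ with
\begin{equation}\label{alpha}
\alpha_{n+1}=A^1_{y_n}\alpha_n+e_n,\qquad \|\alpha\|_\beta<\infty,\qquad Q^<\alpha_0=Q^<\bar d_0 .
\end{equation}
We define
\[
\cM_y(w):=Q(\bar d_0-\alpha_0).
\]
This is linear in $w$ and continuous for the $C^k$ norm. By uniqueness in \eqref{alpha},
\begin{equation}\label{vanish}
\|\bar d\,\|_\beta<\infty\quad\Longrightarrow\quad \cM_y(w)=0 .
\end{equation}

\begin{prop}\label{surj}
For every $y\in S$, the range of $\cM_y$ is $QE_x$.
\end{prop}

\begin{proof}
Let $v_0\in QE_x$. Since $\kappa$ is small, there is $v\in E^s_y$ with $Q^<v=0$ and $Qv=v_0$. Take smooth flow-box coordinates $(\tau,\theta)$ around the embedded arc $\phi^{[-1,0]}y=\{\theta=0\}$. Let $V$ be a smooth section with $V(\phi^\tau y)=A^\tau v$ on the arc. Let $\chi_0$ be a bump function with integral $1$ supported in $(-1,0)$, and let $\chi$ be a bump function with $\chi(0)=1$. Consider
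\[
w=w^\rho:=\chi_0(\tau)\,\chi(\theta/\rho)\,V,\qquad \rho\to0 .
\]
Then $\|w\|_{C^0}=O(1)$ and $\|w\|_{C^k}=O(\rho^{-k})$.

We have $b_w(y)=v$. For each $n\ne0$, $b_w(\phi^ny)=0$ once $\rho$ is small, because $y$ is not periodic. Solve $u=A^1_*u+b_w$ along the orbit of $y$ by the exponentially convergent series of the dichotomy. Dominated convergence gives $u_w(y)\to v$.

An orbit that meets the support of $w$ passes within $O(\rho)$ of $y$ at most one time unit later. By Lemma \ref{BCl} and \eqref{ss}, there is therefore $n_\rho\ge c\rho^{-1/2}$ such that $b_w$ vanishes near $x_n$ for $|n|\le2n_\rho$, and near $y_n$ for $1\le n\le2n_\rho$. For $0\le n\le n_\rho$, \eqref{green} shows that the coefficients of $T_n$ are $O(\rho^{-k}e^{-cn_\rho})$. So \eqref{en} gives
\[
|e_n|\le C\rho^{-k}e^{-cn_\rho}e^{k(\lambda+\eps)n}\qquad(0\le n\le n_\rho).
\]
For $n>n_\rho$ we use $|e_n|\le C\rho^{-k}e^{k(\lambda+\eps)n}$ and $k(\lambda+\eps)\le\beta-\eps-\gamma/2$. It follows that $\|e\|_{\beta-\eps}\to0$ and $\bar d_0\to v$.

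By \eqref{LPest}, $\alpha_0\to0$, and so $\cM_y(w^\rho)\to v_0$. The range of $\cM_y$ is a finite-dimensional subspace, so it contains $v_0$.
\end{proof}

\subsection{Two Orbits of the Perturbed System}

Fix smooth sections $w_1,\dots,w_d$. Let $N$ be a large integer, and let
\[
\sigma:=e^{-2\gamma N/3},\qquad |s|\le\sigma,\qquad y\in S .
\]
Constants may now depend on the $w_i$, but not on $N$, $n$, $s$, or $y$. The symbol $o$ refers to $N\to\infty$.

Let $\phi_s(z)$ be the base coordinate of $g_s(h_s(z),z)$. By Lemma \ref{response}, $\phi_s-\phi^1=O(\sigma)$ in $C^{k-1}$. For a sequence $p=(p_n)_{0\le n\le N}$ of base points, let $\cT_1(p,s)$ be the solution given by Lemma \ref{LP} for $M_n=B_n$, $\omega=\eps$, zero boundary data, and
\[
R_n=\phi_s(p_n)-B_np_n=O(\sigma+|p_n|^2).
\]
Since $\sigma e^{2\eps N}\to0$, the map $\cT_1(\cdot,s)$ sends a ball $\|p\|_\eps\le K_1\sigma$ into itself. It is continuous in $(p,s)$ by Lemma \ref{cont}, and its fixed points are orbits of $\phi_s$.

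We look for a second orbit that follows $y_n$. For $p$ in the above ball, let
\[
(g,\hat p_n,M_n,\omega):=
\begin{cases}
(\phi_s,\ p_n,\ B_n,\ \lambda+3\eps)&\text{if }k\ge2,\\
(g_s,\ (h_s(p_n),p_n),\ L_n,\ \lambda+\gamma)&\text{if }k=1,
\end{cases}
\]
and put $q_n:=\hat p_n+y_n+\zeta_n$. If $\hat p$ is an orbit of $g$, then $q$ is an orbit exactly when $\zeta_{n+1}=M_n\zeta_n+R_n$, where now
\[
R_n:=g(q_n)-g(\hat p_n)-y_{n+1}-M_n\zeta_n .
\]
Let $g_0$ denote the unperturbed map, $\phi^1$ or $\Phi^1$. In both cases $g-g_0=O(\sigma)$ in $C^1$. Adding and subtracting $g_0(y_n+\zeta_n)$, we get
\begin{equation}\label{Rn}
|R_n|\le\big(C\sigma e^{\eps n}+C_0|\zeta_n|\big)\big(|y_n|+|\zeta_n|\big),
\end{equation}
where $C_0$ depends only on $F$. On a ball $\|\zeta\|_\omega\le K_2\sigma$, this and \eqref{ss} give
\[
\|R\|_{\omega-\eps}\le C\sigma+C_1\kappa K_2\sigma+o(\sigma).
\]
Here $C$ does not depend on $K_2$, and $C_1$ depends on neither $K_2$, $\kappa$, nor the $w_i$.

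Let $\cT_2(p,\zeta,s)$ be the solution given by Lemma \ref{LP} for this $R$, with boundary data to be specified below. Suppose that these data contribute at most $C\sigma$ to \eqref{LPest}, with $C$ independent of $K_2$. Since $\kappa$ is small, $\cT_2$ then maps the ball into itself, provided that $K_2$ and then $N$ are large.

\subsection{The Case $k\ge2$}

Take $d=1$, an arbitrary $w_1=w$, $s=\sigma$, a fixed $y\in S$, and zero boundary data for $\cT_2$. Brouwer's theorem gives orbits $p$ and $q$ of $\phi_s$ with
\[
|p_n|+|q_n-y_n|\le C\sigma e^{\eps n},\qquad |q_n-p_n|\le Ce^{(\lambda+3\eps)n}\qquad(0\le n\le N).
\]
Let $T_n^s$ be the Taylor polynomial of degree $k-1$ of $h_s$ at $p_n$, and let $d_n:=h_s(q_n)-T^s_n(q_n)$. The bound on $\|h_s\|_{C^k}$ gives
\begin{equation}\label{dn}
|d_n|\le Ce^{k(\lambda+3\eps)n}.
\end{equation}

By Lemma \ref{response}, the coefficients of $T^s_n$ are $O(\sigma)$. Hence $g_s$ maps the graph of $T_n^s$ to the graph of a smooth function $\tilde T_{n+1}$ whose $C^k$ norm is $O(\sigma)$. Since the graph of $h_s$ is invariant, the Taylor polynomial of $\tilde T_{n+1}$ at $p_{n+1}$ is $T^s_{n+1}$. So
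\[
\tilde T_{n+1}(q_{n+1})-T^s_{n+1}(q_{n+1})=O(\sigma|q_{n+1}-p_{n+1}|^k).
\]
Comparing the images of $(h_s(q_n),q_n)$ and $(T^s_n(q_n),q_n)$, we also find
\[
h_s(q_{n+1})-\tilde T_{n+1}(q_{n+1})=A^1_{q_n}d_n+O(\sigma|d_n|).
\]
Together with \eqref{dn}, these give
\[
d_{n+1}=A^1_{y_n}d_n+O\big(\sigma e^{\eps n}e^{k(\lambda+3\eps)n}\big).
\]

Apply \eqref{LPest} with $\omega=\beta$. The error term has $\|\cdot\|_{\beta-\eps}$-norm $O(\sigma)$, and $d_0=O(\sigma)$. By \eqref{dn}, the terminal term is $O(e^{((3k+2)\eps-\gamma)N})=o(\sigma)$. Hence $\|d\|_\beta\le C\sigma$.

For each fixed $n$, Lemma \ref{response} shows that $d_n/\sigma\to\bar d_n$ as $N\to\infty$. Therefore $\|\bar d\,\|_\beta<\infty$, and $\cM_y(w)=0$ by \eqref{vanish}. Since $w$ was arbitrary, this contradicts Proposition \ref{surj}.

\subsection{The Case $k=1$}

Now $\omega=\beta=\lambda+\gamma$. We construct an orbit whose height lies in $\cK$ at time $0$ and outside $\cK$ at time $N$.

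\emph{The target.}
Choose unit vectors $a_*\in E_{x_N}$ and $z_*\in T_{x_N}\Gamma$ in the Oseledets spaces with exponents $\nu$ and $\lambda$, and let $V:=(a_*,z_*)$. Changing the sign of $z_*$ if necessary, we have $1\le|\pi_NV|\le Ce^{\eps N}$. The set $\pi_N\phi^N(S)$ bounds a compact neighborhood of $0$ in the range of $\pi_N$, so it meets every ray. Hence there are $y=y^{(N)}\in S$ and $\ell>0$ with $\pi_Ny_N=\ell\,\pi_NV$. By \eqref{ss},
\begin{equation}\label{ell}
c\,e^{(\lambda-2\eps)N}\le\ell\le Ce^{(\lambda+\eps)N}.
\end{equation}
The vector $\ell V-y_N$ has components only for $\nu$ and for tangential exponents other than $\lambda$. So it lies in the range of $P_N^>$.

Restrict $N$ to a subsequence along which $y^{(N)}\to y^*\in S$. No forcing term has been used so far. By Proposition \ref{surj}, we can choose $w_1,\dots,w_d$ and identify $\R^d$ with $QE_x$ so that $\cM_{y^*}(w_s)=s$.

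\emph{The fixed point problem.}
Write $a(\cdot)$ and $z(\cdot)$ for the fiber and base coordinates. The height of $q_n$ is
\[
H_n=a(\zeta_n)+h_s(p_n)-h_s(z(q_n)).
\]
The range of $P_0^<$ is the sum of the Oseledets space for $\lambda$ and the spaces for the normal exponents below $\beta$. The fiber coordinate maps the sum of the latter spaces isomorphically onto $Q^<E_x$, and $a\circ P_0^<=Q^<\circ a$.

As initial datum for $\cT_2$, take the vector in that sum whose fiber coordinate is $Q^<(h_s(z(q_0))-h_s(p_0))$. It is $O(\sigma)$, independently of $K_2$. As terminal datum take $\ell V-y_N$, which contributes $O(e^{(2\eps-\gamma)N})=o(\sigma)$ to \eqref{LPest}. Finally, let $\cT_3(p,\zeta,s)$ be the point of the ball $|s|\le\sigma$ nearest to $s+QH_0$.

By Brouwer's theorem, $(\cT_1,\cT_2,\cT_3)$ has a fixed point in the product of the three balls. At the fixed point, $\hat p$ and $q$ are orbits of $g_s$, and
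\begin{equation}\label{fixed}
Q^<H_0=0,\qquad q_N-\hat p_N=\ell V+P_N^<\zeta_N .
\end{equation}

\emph{The height at time $0$.}
We claim that $|s|<\sigma$ for large $N$. Otherwise, along a subsequence, $|s|=\sigma$, $s/\sigma\to\hat s$, and $a(\zeta_n)/\sigma\to\alpha_n$ for every $n$, with $\|\alpha\|_\beta<\infty$. Let $w:=w_{\hat s}$, and form $\bar d_n$ and $e_n$ from $w$ and $y^*$.

For fixed $n$ we have $z(q_n)\to y_n^*$ and, by Lemma \ref{response}, $H_n/\sigma\to\alpha_n-\bar d_n$. The limit of $a(q_n)/\sigma$ and the sequence $u_w(y_n^*)$ both solve
\[
a_{n+1}=A^1_{y^*_n}a_n+b_w(y^*_{n+1}).
\]
Their difference is $\alpha_n-\bar d_n$, which therefore solves the homogeneous equation. By \eqref{fixed}, it follows that $\alpha$ satisfies \eqref{alpha}. Hence
\[
QH_0/\sigma\to-\cM_{y^*}(w)=-\hat s .
\]
So $s+QH_0=o(\sigma)$. This is incompatible with $\cT_3(p,\zeta,s)=s$ and $|s|=\sigma$, and the claim follows.

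Since $|s|<\sigma$, the equation $\cT_3(p,\zeta,s)=s$ means that $QH_0=0$. With \eqref{fixed}, this shows that $H_0\in E^u_x$ in the trivialization. As $\kappa$ is small, $H_0$ lies in the cone $\cK$ at $z(q_0)$. All the $a(q_n)$ are $O(\sigma)$, so \eqref{cone} gives $H_N\in\cK$.

\emph{The height at time $N$.}
Insert $|\zeta_n|\le K_2\sigma e^{(\lambda+\gamma)n}$ and \eqref{ss} into \eqref{Rn}. Since $\lambda+2\gamma<0$,
\[
|R_n|\le C\big(\sigma e^{2\eps N}+\sigma^2e^{(\gamma+\eps)N}\big)e^{\lambda n}\le Ce^{-\gamma N/4}e^{\lambda n}.
\]
Apply \eqref{LPest} to the sequence $P_n^<\zeta_n$ with the weight $\lambda+2\eps$, which defines the same projections as $\beta$. Using \eqref{ell}, we get
\[
|P_N^<\zeta_N|\le Ce^{(\lambda+2\eps-\gamma/4)N}=o(\ell).
\]
The point $\hat p_N$ lies on the graph of $h_s$, and $\|h_s\|_{C^1}\le\eta$. So \eqref{fixed} gives
\[
H_N=\ell\,\big(a_*+O(\eta)+o(1)\big),
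\]
where the constant in $O(\eta)$ depends only on the atlas. Here $a_*$ is a unit vector of $E^s_{x_N}$, and the distance from $z(q_N)$ to $x_N$ tends to $0$. Since $\eta$ is small, $H_N\notin\cK$. This contradiction completes the proof of Theorem \ref{thm2}. \qed

\section{Applications}\label{S4}

\subsection{Diffeomorphisms}

For a diffeomorphism $f$ of $M$ with $f(\Gamma)=\Gamma$, the definitions are the same, with integer time.

\begin{cor}\label{cor:maps}
Theorem \ref{thm1} holds for diffeomorphisms, with $\dim\Gamma\ge1$. Theorem \ref{thm2} holds for diffeomorphisms, provided that in case {\rm(c)} the map preserves each side of $\Gamma$.
\end{cor}

\begin{proof}
Write $f=f_0\circ f_1$, with $f_0$ smooth and $f_1$ a $C^r$ map close to the identity. Geodesic interpolation shows that $f_1$ is the time-one map of a time-dependent $C^r$ field that vanishes for $t$ near $0$ and $1$. Thus $f$ is the return map of a $C^r$ field $F$ on the smooth mapping torus of $f_0$. The orbits through $\Gamma$ form an invariant $C^r$ manifold $\tilde\Gamma$ of dimension $\dim\Gamma+1$.

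A field $G$ that is $C^r$-close to $F$ has a return map $g$ that is $C^r$-close to $f$. If $\Gamma$ is $(r,k)$-persistent, the largest $G$-invariant subset of a thin neighborhood of $\tilde\Gamma$ consists of the orbits through the graph of $h_g$. This is a $C^k$ manifold that is $C^k$-close to $\tilde\Gamma$. So $\tilde\Gamma$ is $(r,k)$-persistent. Hypothesis \ref{H2} also passes to $\tilde\Gamma$. Finally, the $k$-normal hyperbolicity of $\tilde\Gamma$ implies that of $\Gamma$.
\end{proof}

The excluded case of a fixed point is covered by the index argument in the proof of Proposition \ref{noadj}, applied to the suspension.

\subsection{Smoothness without Closeness}

Even with no bound on the perturbed manifolds, their smoothness alone forces hyperbolicity for most vector fields.

\begin{cor}
Let $2\le r<\infty$ and $\dim\Gamma\ge2$. Let $\cU$ be an open set of $C^r$ fields, for each of which the largest invariant subset of $U$ is a $C^r$ graph over $\Gamma$ contained in $\interior U$. Then this graph is $r$-normally hyperbolic for all fields in an open and dense subset of $\cU$.
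\end{cor}

\begin{proof}
The largest invariant subset of $U$ is upper semicontinuous in $G$, so $h_G$ depends continuously on $G$ in $C^0$. Hence the sets $\{G:\|h_G\|_{C^r}\le j\}$ are closed in $\cU$. By Baire's theorem, $\|h_G\|_{C^r}$ is locally bounded on an open and dense set. The last sentence of Theorem \ref{thm1} applies at each point of this set.
\end{proof}

\subsection{Destruction of Tori by Trigonometric Polynomials}

On $\R^n\times\mathbb T^m$, consider a smooth system and its perturbations
\begin{equation}\label{trig}
\dot a=f(a,z)+\delta a+w(z),\qquad \dot z=g(a,z),\qquad\text{where } f(0,z)=0 .
\end{equation}
Fix any norm on the space of $\R^n$-valued trigonometric polynomials, for example an analytic norm.

\begin{cor}
Suppose that, for $\delta=0$ and $w=0$, the torus $\{a=0\}$ is asymptotically stable but not $k$-normally hyperbolic. Then there is $\eta>0$ with the following property. For every compact neighborhood $U$ of the torus, there are arbitrarily small $\delta$ and arbitrarily small trigonometric polynomials $w$ such that the largest invariant subset of $U$ for \eqref{trig} is not a graph of $C^k$ norm at most $\eta$.
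\end{cor}

\begin{proof}
The proof of Theorem \ref{thm2} in case (b) uses only the fields $F+\delta Z+w_s$, with $\delta$ and $s$ arbitrarily small, and only the bound $\eta$ on their graphs. Trigonometric polynomials are dense in $C^k$, and $\cM_y$ is continuous for that norm. So $\cM_y$ remains surjective on them, and the $w_i$ can be chosen among them.
\end{proof}

\subsection{A Lower Bound for the Spectral Gap}

Theorem \ref{thm1} is quantitative. The size of the admissible perturbations bounds the strength of the hyperbolicity from below.

\begin{cor}
In the setting of Theorem \ref{thm1}, let $\eps_0$ and $B$ satisfy \eqref{eB}. For every ergodic measure on $\Gamma$, every normal exponent $\nu$, and every exponent $\lambda$ on $T\Gamma/\R F$,
\[
|\nu-r\lambda|\ge(2/\pi)^r\,\eps_0/B .
\]
\end{cor}

\begin{proof}
Reversing time if necessary, let $\nu<0$. The function $m$ of Subsection \ref{rates} has two-sided exponent $r\lambda-\nu>0$. By \eqref{keyineq}, $I(t):=\int_{-\infty}^tm$ satisfies $I\le KI'$. So $Km(t)\ge I(0)e^{t/K}$ for $t\ge0$, and $r\lambda-\nu\ge1/K$.
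\end{proof}

\appendix
\section{Results Quoted from the Literature}\label{app}

In (A1) and (A2), the flow is $C^2$, $\mu$ is an ergodic probability measure on $\Gamma$, and the statements hold for $\mu$-almost every $x$. Such points are called typical. The \emph{tangential} and \emph{normal} exponents of $\mu$ are those of $D\phi^t$ and $A^t$.

\begin{enumerate}
\item[(A1)] \emph{Oseledets' theorem} \cite{BP}. The point $x$ is recurrent. Each of $D\Phi^t$, $D\phi^t$, $A^t$, their invariant quotients, and their duals has an invariant splitting along the orbit of $x$ into spaces with exact two-sided exponents. For every $\eps>0$, the projections at time $i$ have norm at most $Ce^{\eps|i|}$. On the space with exponent $\lambda$, the transition from time $i$ to time $n$ has norm at most $Ce^{\lambda(n-i)+\eps|n-i|+\eps|i|}$. The Oseledets spaces of $T_xM$ intersect $T_x\Gamma$ in those of $T_x\Gamma$, and they project onto those of $E_x$.

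\item[(A2)] \emph{Stable discs} \cite{BP,Ru}. For the flow on $M$ or on $\Gamma$ and for $\omega<0$, there is a $C^1$ disc through $x$ tangent to the sum of the spaces with exponents at most $\omega$. Its forward images and their tangent vectors shrink exponentially. In Lyapunov charts these images are $1$-Lipschitz graphs over the corresponding sums. If the sum consists of a single exponent $\lambda$, each iterate multiplies the graph coordinate in length by a factor arbitrarily close to $e^\lambda$. The charts distort lengths at time $n$ by at most $Ce^{\eps n}$, with $\eps$ arbitrarily small, and this gives \eqref{ss}. Unstable discs are obtained by reversing time.

\item[(A3)] \emph{Uniform growth rates} \cite{Sc}. For a continuous subadditive cocycle over a flow on a compact metric space, the uniform growth rate is the maximum of the growth rates of the ergodic measures. Thus $A^t$ contracts uniformly if all normal exponents are negative. Likewise, a $0$-normally hyperbolic $\Gamma$ is $k$-normally hyperbolic if and only if $\nu^-<k\lambda<\nu^+$ for every ergodic measure, all its tangential exponents $\lambda$, and all its negative and positive normal exponents $\nu^-$ and $\nu^+$.

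\item[(A4)] \emph{Perron's criterion} \cite[Section 7.6]{He}. Let $A_j$ be a bounded sequence of linear maps. If $a_{j+1}=A_ja_j+b_j$ has a unique bounded solution on $\Z$ for each bounded $b$, then it has an exponential dichotomy. The constants depend only on $\sup\|A_j\|$ and on the norm of the solution operator. For a continuous cocycle, dichotomies with uniform constants along all orbits define a continuous hyperbolic splitting.

\item[(A5)] \emph{Continuation of the Conley index} \cite{Co}. The index is constant along a continuous family of flows with a common isolating neighborhood. For a hyperbolic equilibrium with $i$ unstable directions, its $\Z_2$-homology is nonzero exactly in degree $i$. For a hyperbolic periodic orbit with $i$ unstable multipliers, it is nonzero exactly in degrees $i$ and $i+1$.

\item[(A6)] \emph{The Kakutani--Fan--Glicksberg theorem} \cite{Fa}. A correspondence from a nonempty compact convex subset of a Hausdorff locally convex space to itself, with nonempty convex values and closed graph, has a fixed point.

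\item[(A7)] \emph{The Kupka--Smale theorem} \cite{PM}. The $C^r$ vector fields on a closed manifold whose equilibria and periodic orbits are all hyperbolic are dense in the $C^r$ topology.
\end{enumerate}

\end{document}
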